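\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cJ}{\mathcal J}
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\bra}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}[section]

\title[Water waves beyond the KdV time scale]{Normal form energies and the lifespan of gravity water waves beyond the KdV time scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the lifespan of two-dimensional gravity water waves over a flat bottom at depth one, for data of small amplitude $\ep$ and wavelength $\delta^{-1}\ge1$. If the Ursell number $\ep/\delta^2$ is bounded, we prove that the solution exists and keeps its amplitude and length scales for
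\[|t|\le\frac{T}{\ep^2\delta},\]
with $T$ independent of $\ep$ and $\delta$. In the Korteweg--de Vries regime $\ep\sim\delta^2$, this extends the existence time $\delta^{-3}$ of Craig and of Schneider and Wayne to $\delta^{-5}$. The rescaled profiles may be large, and need be neither localized nor unidirectional. It also follows that, for $\delta^2\ll\ep\ll\delta^{8/7}$, water waves stay smooth long after the breaking time of the shallow water equations.

\medskip

The proof is a normal form reduction at the level of a Sobolev energy, modeled on the argument of Ahn and Kwak for Gevrey energies. It has two further ingredients. The first is a symmetric form of the equations whose error terms gain a factor $\delta$ and lose no derivatives. The second is a boundary correction, built from a KdV conservation law, which cancels the leading part of the quartic remainder.
\end{abstract}

\maketitle

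\section{Introduction}

\subsection{Problem setting}
The Korteweg--de Vries (KdV) equation was derived in \cite{KdV} to describe long waves of small amplitude on a layer of water. Its solutions are global and bounded in every Sobolev norm. This paper is concerned with how long the water waves themselves share this property.

We consider an ideal irrotational fluid in the domain $\{(x,y)\in\R^2:-1<y<\eta(t,x)\}$, with unit gravity and no surface tension. Let $\psi$ be the velocity potential on the surface and $G(\eta)$ the Dirichlet--Neumann operator. In the formulation of \cite{Zakharov,CS}, the equations are
\begin{equation}\label{eq:ww}
\begin{cases}
\eta_t=G(\eta)\psi,\\[1mm]
\displaystyle\psi_t+\eta+\frac12\psi_x^2-\frac{(G(\eta)\psi+\eta_x\psi_x)^2}{2(1+\eta_x^2)}=0.
\end{cases}
\end{equation}
They conserve the Hamiltonian $\mathcal H=\frac12\int(\eta^2+\psi G(\eta)\psi)\,dx$, and their dispersion relation is
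\[\omega(\xi):=\xi\Big(\frac{\tanh\xi}{\xi}\Big)^{1/2}=\xi-\frac{\xi^3}6+O(\xi^5).\]
We take initial data of the form
\begin{equation}\label{eq:data}
\eta(0,x)=\ep f(\delta x),\qquad \psi_x(0,x)=\ep g(\delta x),\qquad 0<\delta\le1.
\end{equation}
When $\ep\sim\delta^2$, nonlinearity and dispersion both act on the time scale $(\ep\delta)^{-1}\sim\delta^{-3}$. This is the KdV regime.

\medskip

The local theory of water waves is well understood; see \cite{Wu97,Lannes05,ABZ} and the monograph \cite{Lannes}. In the KdV regime, Kano and Nishida \cite{KN} justified the long wave expansion for analytic data. Existence on the time scale $\delta^{-3}$ was proved by Craig \cite{Craig} and, for counter-propagating waves, by Schneider and Wayne \cite{SW}. Later developments include \cite{BCL,Wright,Iguchi}. Alvarez-Samaniego and Lannes \cite{AL} obtained the existence time $(\ep\delta)^{-1}$ uniformly in the two parameters. Bambusi \cite{Bambusi} showed that the normal form of \eqref{eq:ww} is still integrable at the order following KdV, which suggests that solutions live considerably longer.

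\medskip

In infinite depth, much longer lifespans are available. Data of size $\ep$ live for a time $\ep^{-2}$ \cite{HIT}, and for a time $\ep^{-3}$ in the periodic case \cite{BFP}. Small localized data give almost global \cite{Wu09} and in fact global solutions \cite{IP,AD}. In finite depth, the closest result to ours is that of Harrop-Griffiths, Ifrim, and Tataru \cite{HGIT}, who proved that data of size $\epsilon$ in an $L^2$-based Sobolev norm live for a time of order $\epsilon^{-2}$. The data \eqref{eq:data} have $L^2$ norm of order $\ep\delta^{-1/2}$, so this time is $\delta\ep^{-2}$. In the KdV regime it is again $\delta^{-3}$.

To our knowledge, it has remained open whether general water waves in the KdV regime exist for a time $\delta^{-3-a}$, for any $a>0$. The natural target is $\delta^{-5}$, the time at which the terms neglected by the KdV and Boussinesq models can first have an effect of order one.

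\subsection{Main result}
We reach this time scale. Write $H^\infty:=\bigcap_sH^s(\R)$.

\begin{thm}\label{thm:main}
There is an absolute constant $m_0$ with the following property. For every integer $m\ge m_0$ and every $U\ge1$, there exist $\ep_0,T,C>0$ such that, if
\[0<\delta\le1,\qquad0<\ep\le\min\{\ep_0,U\delta^2\},\]
and if the real-valued functions $f,g\in H^\infty$ satisfy $\|f\|_{H^{m+2}}+\|g\|_{H^{m+2}}\le1$, then \eqref{eq:ww}--\eqref{eq:data} has a unique smooth solution on the interval
\[|t|\le\frac T{\ep^2\delta}.\]
On this interval,
\begin{equation}\label{eq:mainbound}
\|\p_x^j\eta(t)\|_{L^2}+\|\p_x^j\psi_x(t)\|_{L^2}\le C\ep\delta^{j-1/2},\qquad0\le j\le m.
\end{equation}
\end{thm}

\begin{rem}
For $\ep=U\delta^2$, the lifespan is of order $\delta^{-5}$. Since $U$ is arbitrary, so is the size of the KdV profiles. In general, Theorem \ref{thm:main} improves the lifespan in \cite{AL} by a factor $\ep^{-1}$ and the one in \cite{HGIT} by a factor $\delta^{-2}$. In the dimensionless time $\delta t$ used in \cite{Lannes}, it replaces $\ep^{-1}$ by $\ep^{-2}$.
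\end{rem}

The theorem also gives information for large Ursell numbers.

\begin{cor}\label{cor:ursell}
Let $m$, $f$, and $g$ be as in Theorem \ref{thm:main}. There exist $\ep_1,T,C>0$, depending only on $m$, such that if $0<\delta\le1$, $\ep\ge\delta^2$, and $\ep^2/\delta\le\ep_1$, then the solution exists and satisfies
\[\|\eta_x(t)\|_{L^\infty}\le C\ep^2/\delta\qquad\text{for}\quad|t|\le T(\delta/\ep^2)^{5/3}.\]
\end{cor}

\begin{rem}
For $\ep\gg\delta^2$, the flow is described at first by the hyperbolic shallow water equations, whose solutions in general break at a time of order $(\ep\delta)^{-1}$. The interval in Corollary \ref{cor:ursell} is much longer than this when $\ep\ll\delta^{8/7}$.
\end{rem}

We use the following standard form of local existence with persistence of regularity.

\begin{thm}[see \cite{Lannes05,Lannes,HGIT}]\label{thm:lwp}
There exist $s_0,c_0>0$ such that, if $(\eta,\psi_x)(0)\in H^\infty\times H^\infty$ has norm at most $c_0$ in $H^{s_0}\times H^{s_0}$, then \eqref{eq:ww} has a unique solution with $(\eta,\psi_x)\in C^\infty([-1,1];H^\infty\times H^\infty)$.
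\end{thm}

Our a priori estimate follows the scheme that Ahn and Kwak \cite{AK} used for the radius of analyticity of periodic KdV-type equations. They apply the normal form to a weighted energy. The symmetrized cubic multiplier has a cancellation that matches the factorization $\Phi_3=k_1k_2k_3Q_3$ of the phase, and division by the phase leads to an identity
\begin{equation}\label{eq:scheme}
E(t)=E(0)+B(t)-B(0)+\int_0^tR_4(t')\,dt',
\end{equation}
in which only the last term accumulates. For co-propagating water waves the phase has the same factorization. On the line it vanishes whenever one frequency does, so the cancellation in the energy is essential.

Here $E$ is the square of a homogeneous Sobolev norm, and two obstacles arise. The first is that \eqref{eq:ww} is quasilinear. In Section \ref{sec:prelim}, we reduce it to a system
\[\p_tu_\pm+b\,\p u_\pm\pm ic\,\omega(D)u_\pm=N_\pm\]
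with real coefficients $b$ and $c$, where $N_\pm$ loses no derivatives and gains a factor $\delta$.

The second obstacle is that one division by $\Phi_3$ gives a boundary term of relative size $\ep/\delta^2$ and a remainder of relative size $\ep^2/\delta$. In the KdV regime nothing is gained. We therefore put into $B$ the whole nonlinear part of a KdV conservation law for each of the two waves, together with a term accounting for the transport of each wave by the other. The cubic multiplier that is left for co-propagating waves vanishes to two more orders at the origin. After dividing it by the phase, we obtain a remainder of relative size $\ep^2\delta$. The boundary term can be as large as $E$, but it enters only once, and it is controlled by interpolation with the Hamiltonian.

\begin{rem}
Normal forms for dispersive equations originate in \cite{Shatah1985}. Cubic modified energies for quasilinear problems were introduced in \cite{HITW,HIT}, and the fact that they remain bounded in finite depth, despite the resonances at frequency zero, is due to \cite{HGIT}. The conformal formulation is taken from \cite{DZK,Wu97,HGIT}. The use of the tangent angle and the stretching rate is in the spirit of \cite{AM}. The integrals of a nearby integrable system are a classical source of almost conserved quantities; see \cite{BM} for a lattice example.
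\end{rem}

\begin{rem}
We do not know whether the lifespan in Theorem \ref{thm:main} is optimal. We also do not claim that the solution stays close to a fixed pair of KdV solutions on the whole interval.
\end{rem}

\subsection*{Paper organization}
Section \ref{sec:prelim} contains the function spaces and the symmetric form of the equations. The identity \eqref{eq:scheme} is constructed in Section \ref{sec:nf}, and its terms are estimated in Section \ref{sec:est}. Theorem \ref{thm:main} and Corollary \ref{cor:ursell} are proved in Section \ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

Implicit constants may depend on $m$, but never on $\delta\in(0,1]$ or $\ep$. The letter $\kappa$ denotes an absolute constant, independent of $m$, which is enlarged finitely many times. We take $m_0\ge\max\{s_0,\kappa+10\}$.

We write $\p$ for the spatial derivative, $D=-i\p$, $\bra\xi=(1+\xi^2)^{1/2}$, and $\bra{f,g}=\int fg$. Fix a smooth even function $0\le P\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. We use the multipliers $P=P(D)$ and
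\[\cT:=i\tanh D,\quad K:=D\coth D,\quad S:=1+\cT^2,\quad\Lambda:=i\omega(D),\quad\Pi:=\p^{-1}(1-P).\]
Thus $\cT=K^{-1}\p$, $S=\operatorname{sech}^2D$, and $\Lambda=K^{-1/2}\p=K^{1/2}\cT$. Factors of $2\pi$ are absorbed into the measures.

\subsection{Function spaces}
Define
\[\|f\|_{j,r}:=\delta^{1/2}\big\|\bra{\xi/\delta}^j\bra\xi^r\widehat f\big\|_{L^2},\qquad\|f\|_j:=\|f\|_{j,0},\]
so that $\|f(\delta\,\cdot)\|_j=\|f\|_{H^j}$. Let $j\ge m-2$ and $|r|\le2$. The weight is then nondecreasing in $|\xi|$ and doubling. The Cauchy--Schwarz and Young inequalities give
\begin{equation}\label{eq:algebra}
\big\|\bra{\xi/\delta}^{j-3}\widehat f\big\|_{L^1}\lesssim\|f\|_{j,r},\qquad\|fg\|_{j,r}\lesssim\|\widehat f\|_{L^1}\|g\|_{j,r}+\|f\|_{j,r}\|\widehat g\|_{L^1}.
\end{equation}
In particular, these are algebra norms, uniformly in $\delta$.

Let $\Gamma_d:=\{\xi\in\R^d:\xi_1+\dots+\xi_d=0\}$. We denote by $\Xi_1\ge\Xi_2\ge\Xi_3$ the three largest of the numbers $|\xi_i|$.

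\begin{lem}\label{lem:multi}
Let $d\ge3$, $k\ge0$, $l\in\{0,1\}$, and $j_1,\dots,j_d\in\{m-2,m-1,m\}$. Suppose that $|\mu|\lesssim\Xi_1^k\Xi_3^l\bra{\Xi_3}^\kappa$ on $\Gamma_d$, and that $j_a+j_b\ge k$ whenever $\xi_a,\xi_b$ are the two largest frequencies and $\mu(\xi)\ne0$. Then
\[\Big|\int_{\Gamma_d}\mu\prod_{i=1}^d\widehat f_i(\xi_i)\Big|\lesssim\delta^{k+l-1}\prod_{i=1}^d\|f_i\|_{j_i}.\]
\end{lem}

\begin{proof}
Since $\Xi_1\sim\Xi_2$, we have $|\mu|\lesssim\delta^{k+l}\bra{\xi_a/\delta}^{j_a}\bra{\xi_b/\delta}^{j_b}\bra{\Xi_3/\delta}^{\kappa+1}$. Place the factors $a$ and $b$ in $L^2_\xi$ and the others in $L^1_\xi$, and use \eqref{eq:algebra}.
\end{proof}

We write $f\in\cO^r$ if $\|f\|_{m,r}\lesssim1$, and $f\in\cD^r$ if $\|f\|_{m-1,r+1}\lesssim\delta$. The index $r$ measures regularity, and $\cD$ indicates that $f$ has the size of a derivative. We say that a multiplier $\ell(D)$ has order $k$ if $|\ell|+\bra\xi|\ell'|\lesssim\bra\xi^k$.

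\begin{lem}[Products and commutators]\label{lem:calculus}
For indices in $[-3/2,1]$, we have
\[\delta\cO^r\subset\cD^r\subset\cO^r,\quad\p\cO^r\subset\cD^{r-1},\quad\cT\cO^r\subset\cD^r,\quad\cO^r\cD^r\subset\cD^r,\quad\cD^r\cD^r\subset\delta\cO^r.\]
If $L$ has order $k$, $\p f\in\cD^{r_1-1}$, and $g\in\cD^{r_2}$, then
\begin{equation}\label{eq:comm}
[L,f]g\in\delta\cO^r\qquad\text{for}\quad r\le\min\{r_2-k+1,\ r_1-\max(k,0)\}.
\end{equation}
\end{lem}

\begin{proof}
The inclusions follow from $\bra\xi\le\bra{\xi/\delta}\le\delta^{-1}\bra\xi$ and \eqref{eq:algebra}, since $\|\widehat f\|_{L^1}\lesssim\delta$ for $f\in\cD^r$. The commutator is a bilinear operator acting on $(\p f,g)$, with symbol
\[\frac{\ell(\xi_1+\xi_2)-\ell(\xi_2)}{i\xi_1}.\]
This is $O(\bra{\xi_2}^{k-1})$ if $|\xi_1|\le|\xi_2|/2$, and $O(\bra{\xi_1}^{\max(k,0)-1})$ otherwise. Place $\widehat{\p f}$ in $L^1$ in the first region and $\widehat g$ in $L^1$ in the second.
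\end{proof}

Below, the coefficient $b$ is bounded and $\p b\in H^\infty$, but $b$ need not decay. Fourier representations that involve only $\p b$ remain valid, as one sees by replacing $b$ with $P(\cdot/n)b$ and letting $n\to\infty$.

\subsection{Conformal variables}
Consider a smooth solution with $\eta$ small in $H^6$. Let $\beta$ be the bounded harmonic function in the fluid that equals $0$ on the surface and $-1$ on the bottom. By elliptic regularity, $\beta-y$ lies in all Sobolev spaces and is small in $C^1$. Together with a conjugate function $\alpha$, chosen smoothly in $t$, it maps the fluid conformally onto the strip $-1<\beta<0$. Let $z(t,\alpha)=x+iy$ be the resulting parametrization of the surface. From now on, $\p=\p_\alpha$.

Suppose that $h$ is the trace on $\beta=0$ of a function that is holomorphic in the strip and real on the bottom. If this function lies in all Sobolev spaces, up to a real constant, the Fourier transform gives
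\begin{equation}\label{eq:hol}
\Im h=\cT\Re h,\qquad\p\Re h=K\Im h.
\end{equation}
The second identity only requires the derivative and the imaginary part to lie in these spaces. Let $w$ be the holomorphic complex velocity, so that the fluid velocity is $\overline w$. We can then write
\[z_\alpha=e^{\tau+i\theta},\quad\theta=\cT\tau,\quad H:=e^\tau,\qquad w=V+iW,\quad W=\cT V.\]
With $\varphi:=\psi\circ x$, we also have
\begin{equation}\label{eq:dictionary}
x_\alpha=1+Ky,\qquad wz_\alpha=(1+i\cT)\varphi_\alpha,\qquad2\mathcal H=\int y^2x_\alpha\,d\alpha+\bra{\varphi_\alpha,K^{-1}\varphi_\alpha}.
\end{equation}
The kinematic condition says that $D_tz=\overline w$, where $D_t:=\p_t+b\p$ for a real function $b$. Since the pressure gradient is normal to the surface, there is a real function $A$ such that
\begin{equation}\label{eq:euler}
D_tw=i-iA/z_\alpha,\qquad\text{that is,}\qquad D_tV=-\frac AH\sin\theta,\quad D_tW=1-\frac AH\cos\theta.
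\end{equation}
Finally, define real functions $q$ and $p$ by $q+ip:=\overline w_\alpha/z_\alpha$. In particular, $Hq=V_\alpha\cos\theta-W_\alpha\sin\theta$.

\begin{lem}\label{lem:conformal}
We have
\begin{gather}
D_t(\tau+i\theta)=q+ip-b_\alpha,\qquad D_tq=p^2-q^2-AH^{-2}\theta_\alpha,\label{eq:tauq}\\
A=x_\alpha+\cT y_\alpha+2[\cT,W]W_\alpha+2W\,SV_\alpha,\label{eq:A}\\
b_\alpha=2q+Y(V,h),\qquad h:=H^{-1}\cos\theta-1,\label{eq:b}
\end{gather}
where $Y$ is the bilinear operator with symbol
\begin{equation}\label{eq:Y}
i(\tanh\xi_1-\tanh\xi_2)\big(K(\xi_1+\xi_2)-K(\xi_1-\xi_2)\big)=O(\min\{|\xi_1|,|\xi_2|\}).
\end{equation}
Moreover, $b$ is bounded.
\end{lem}

\begin{proof}
Differentiating $D_tz=\overline w$ gives the first identity in \eqref{eq:tauq}. It implies that $[D_t,z_\alpha^{-1}\p]=-(q+ip)z_\alpha^{-1}\p$. Since $D_t\overline w=-i+iAH^{-2}z_\alpha$, we obtain
\[D_t(q+ip)+(q+ip)^2=i(AH^{-2})_\alpha+iAH^{-2}(\tau_\alpha+i\theta_\alpha).\]
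The real part is the second identity.

Let $\dot w$ be the Eulerian time derivative of $w$. Then \eqref{eq:euler} reads $z_\alpha\dot w=iz_\alpha-\overline ww_\alpha-iA$. Applying \eqref{eq:hol} to the left-hand side, we find
\[A=x_\alpha+\cT y_\alpha+\cT(VV_\alpha+WW_\alpha)-VW_\alpha+WV_\alpha.\]
By \eqref{eq:hol} applied to $ww_\alpha$, the last three terms equal $2\cT(WW_\alpha)+2WV_\alpha$. This proves \eqref{eq:A}.

Next, $1/z_\alpha=1+h+i\cT h$. The second identity in \eqref{eq:hol}, applied to $z_t/z_\alpha=\overline w/z_\alpha-b$, gives
\[b_\alpha=2V_\alpha+\p(Vh+W\cT h)+K(Wh-V\cT h).\]
The right-hand side belongs to $L^1+\p H^\infty$, so $b$ is bounded. We subtract $2q=2V_\alpha(1+h)+2W_\alpha\cT h$. With $t_j=\tanh\xi_j$, the difference has symbol
\[i(t_1-t_2)K(\xi_1+\xi_2)-i(\xi_1-\xi_2)(1-t_1t_2).\]
This equals \eqref{eq:Y}, because $1-t_1t_2=(t_1-t_2)\coth(\xi_1-\xi_2)$. The bound holds since $K$ is even and Lipschitz.
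\end{proof}

\subsection{A symmetric form of the equations}
The formulas above express $q$, $p$, $A$, and $b_\alpha$ in terms of $(\tau,V)$. Set
\[\lambda:=(H/A)^{1/2},\qquad c:=A^{1/2}/H,\qquad\gamma:=\lambda Hq,\]
and introduce the unknowns
\[s:=2(H^{1/2}-1),\qquad\nu:=K^{1/2}(PV+\Pi\gamma),\qquad u_\pm:=s\pm\nu,\qquad u:=(u_+,u_-).\]
For long waves, $u_\pm$ approximate the Riemann invariants of the shallow water equations.

\begin{prop}\label{prop:symmetric}
There is $\rho>0$, independent of $\delta$, such that every smooth solution with $\|\tau\|_m+\|V\|_{m,1/2}\le\rho$ satisfies $\|u\|_m\sim\|\tau\|_m+\|V\|_{m,1/2}$ and
\begin{equation}\label{eq:system}
\p_tu_\pm+b\,\p u_\pm\pm c\Lambda u_\pm=N_\pm.
\end{equation}
Here $b=b_1+b_2$, $c=1+c_1+c_2$, and $N=N_2(u,u)+N_3$, where
\[b_1=K^{-1/2}(u_+-u_-),\qquad c_1=\tfrac14(S-2)(u_++u_-),\]
the symmetric bilinear operator $N_2$ does not depend on $\delta$ or $m$, and
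\begin{equation}\label{eq:bounds}
\begin{aligned}
\|\p b_2\|_{m-1}&\lesssim\delta\|u\|_m^2,&\|c_2\|_m&\lesssim\|u\|_m^2,\\
\|N_2(f,g)\|_m&\lesssim\delta\|f\|_m\|g\|_m,\qquad&\|N_3\|_m&\lesssim\delta\|u\|_m^3.
\end{aligned}
\end{equation}
\end{prop}

\begin{proof}
We replace material derivatives by their values from \eqref{eq:euler} and \eqref{eq:tauq}. Every quantity below is then built from $(\tau,V)$ by multilinear operations and convergent power series. It is therefore analytic on a complex ball $\|\tau\|_m+\|V\|_{m,1/2}<\rho_0$, with $\rho_0$ independent of $\delta$. The main task is to show that $N_\pm\in\delta\cO^0$ uniformly on this ball. We use Lemma \ref{lem:calculus} throughout.

\medskip

\emph{Step 1: the coefficients.} From $\tau\in\cO^0$, $V\in\cO^{1/2}$, and \eqref{eq:Y}, we obtain
\[\theta\in\cD^0,\qquad W\in\cD^{1/2},\qquad Y\in\delta\cO^0,\qquad q,p,\gamma,b_\alpha\in\cD^{-1/2}.\]
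In particular, \eqref{eq:comm} applies to $f=b$ with $r_1=1/2$. Since $x_\alpha=H\cos\theta$, formula \eqref{eq:A} gives $A-H\in\cD^0$. Hence
\[c-1\in\cO^0,\qquad\lambda-1,\ D_tV,\ D_tW\in\cD^0,\qquad D_t\tau,\ D_tz_\alpha\in\cD^{-1/2}.\]
We also have $D_tA\in\cD^{-1/2}$. Indeed,
\begin{align*}
D_t\cT y_\alpha&=\cT D_ty_\alpha+[b,\cT]y_{\alpha\alpha},\\
D_tSV_\alpha&=S\p D_tV+[b,S\p]V_\alpha,\\
D_t\big([\cT,W]W_\alpha\big)&=[\cT,D_tW]W_\alpha+[\cT,W]\p D_tW+[b,\p\cT](WW_\alpha)-W[b,\p\cT]W_\alpha,
\end{align*}
and each commutator on the right lies in $\delta\cO^{-1/2}$.

\medskip

\emph{Step 2: the equation for $s$.} We have
\[\gamma-V_\alpha=(\lambda\cos\theta-1)V_\alpha-\lambda W_\alpha\sin\theta\in\delta\cO^{-1/2},\]
so $\Lambda\nu-\gamma=P(V_\alpha-\gamma)\in\delta\cO^0$. By \eqref{eq:tauq} and \eqref{eq:b},
\[D_ts=-H^{1/2}(q+Y)=-c\gamma-H^{1/2}Y\in-c\Lambda\nu+\delta\cO^0.\]

\medskip

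\emph{Step 3: the equation for $\nu$.} Since $s_\alpha=H^{1/2}\tau_\alpha$, both
\[\cT s-H^{1/2}\theta=[K^{-1},H^{1/2}]\tau_\alpha\quad\text{and}\quad\p\cT s-H^{1/2}\theta_\alpha=[\cT,H^{1/2}]\tau_\alpha\]
lie in $\delta\cO^0$. Using $cH^{1/2}=\lambda^{-1}$, we deduce that
\begin{align*}
D_tV&=-\lambda^{-2}\sin\theta\in-c\cT s+\delta\cO^0,\\
D_t\gamma&=-\lambda^{-1}\theta_\alpha+\lambda H(p^2-q^2)+qD_t(\lambda H)\in-c\,\p\cT s+\delta\cO^{-1/2}.
\end{align*}
Now
\[D_t\nu=K^{1/2}PD_tV+K^{1/2}\Pi D_t\gamma+[b,K^{1/2}P]V_\alpha+[b,K^{1/2}\Pi]\gamma_\alpha.\]
Both multipliers have order $-1/2$. The last two terms therefore lie in $\delta\cO^0$, as do $[K^{1/2}P,c]\cT s$ and $[K^{1/2}\Pi,c]\p\cT s$. Since $P+\Pi\p=1$, it follows that $D_t\nu\in-c\Lambda s+\delta\cO^0$.

\medskip

\emph{Step 4: Taylor expansion.} We have proved \eqref{eq:system} with $N_\pm\in\delta\cO^0$. Each error term above vanishes to second order at $(\tau,V)=0$. The map $(\tau,V)\mapsto(s,\nu)$ is bounded and analytic, with linear part $(\tau,K^{1/2}V)$. It thus has a bounded analytic inverse on a ball whose radius is independent of $\delta$. The linear parts of $b_\alpha$ and $c$ are $2V_\alpha$ and $(S/2-1)\tau$. Cauchy's estimates for $b_\alpha$, $c$, and $N$ as functions of $u$ now give \eqref{eq:bounds}.
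\end{proof}

\begin{lem}\label{lem:n}
Let $n(\xi_1,\xi_2)$ be the symbol of any component of $N_2$. Then $n$ is smooth and odd, it vanishes when $\xi_1\xi_2=0$, and
\begin{equation}\label{eq:n}
|\p_{\xi_1}^i\p_{\xi_2}^jn|\lesssim\bra{\xi_1}^{-i}\bra{\xi_2}^\kappa,\qquad|n|\lesssim|\xi_1|^2|\xi_2|\bra{\xi_2}^\kappa,
\end{equation}
for $|\xi_2|\le|\xi_1|$ and $i+j\le2$. The same holds with $\xi_1$ and $\xi_2$ interchanged.
\end{lem}

\begin{proof}
By construction, $n$ is a finite sum of products $\ell_0(\xi_1+\xi_2)\ell_1(\xi_1)\ell_2(\xi_2)$. Each $\ell_i$ is smooth, and near $\pm\infty$ it is a multiple of a power of $|\xi|$, up to a rapidly decreasing function. Expanding $\ell_0$ about $\xi_1$, we obtain, for $\pm\xi_1\ge\max\{1,2|\xi_2|\}$,
\[n=\sum_{k>0}|\xi_1|^kn_{k,\pm}(\xi_2)+\widetilde n,\]
where the sum is finite and $\widetilde n$ satisfies the first bound in \eqref{eq:n}. Apply \eqref{eq:bounds} with $\delta=1$, with $\widehat g$ a fixed bump function, and with $\widehat f$ a bump function translated to $\pm\infty$. This shows that all the $n_{k,\pm}$ vanish. In the rest of the region $|\xi_2|\le|\xi_1|$, the first bound holds because the derivatives of $n$ grow at most polynomially.

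Next, let $\widehat f$ and $\widehat g$ be bump functions of width $\delta$ centered at $\xi_1$ and $0$. Letting $\delta\to0$ in \eqref{eq:bounds} gives $n(\xi_1,0)=0$, and likewise $n(0,\xi_2)=0$. If $\tau$ and $V$ are reflected in $\alpha$, then $u$, $c$, and $p$ are reflected, whereas $\theta$, $W$, $q$, $b_\alpha$, and $N$ are reflected and change sign. Hence $n$ is odd. It follows that $n/(\xi_1\xi_2)$ is smooth and vanishes at the origin, which gives the second bound.
\end{proof}

\section{Normal form reduction}\label{sec:nf}

Let $u$ be a smooth solution as in Proposition \ref{prop:symmetric}, and define
\[E(t):=\|\p^mu_+(t)\|_{L^2}^2+\|\p^mu_-(t)\|_{L^2}^2.\]
To a family $M=(M^\sigma)$ of symbols on $\Gamma_3$, indexed by $\sigma\in\{\pm\}^3$, we associate the cubic form
\[M[u]:=\sum_\sigma\int_{\Gamma_3}M^\sigma(\xi)\prod_{j=1}^3\widehat u_{\sigma_j}(\xi_j).\]
We always symmetrize $M$ in the pairs $(\sigma_j,\xi_j)$. We call $\sigma$ \emph{pure} if its three signs agree, and \emph{mixed} otherwise. The cubic phase is
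\[\Phi_3^\sigma(\xi):=\sigma_1\omega(\xi_1)+\sigma_2\omega(\xi_2)+\sigma_3\omega(\xi_3).\]

\begin{lem}[Factorization of the phase]\label{lem:phase}
If $\sigma$ is pure, then $\Phi_3^\sigma=\xi_1\xi_2\xi_3Q^\sigma$. If $\sigma_j$ differs from the other two signs, then $\Phi_3^\sigma=\xi_jQ^\sigma$. In both cases, $Q^\sigma$ is smooth and nowhere zero on $\Gamma_3$.

Moreover, in the region $|\xi_3|=\Xi_3$, $\Xi_1\ge1$, with coordinates $(\xi_1,\xi_3)$, the function $\Psi:=\xi_3/\Phi_3^\sigma$ satisfies
\begin{equation}\label{eq:Psi}
|\Psi|+\Xi_1|\p_{\xi_1}\Psi|+|\p_{\xi_3}\Psi|\lesssim\bra{\xi_3}^\kappa.
\end{equation}
\end{lem}

\begin{proof}
We have
\[\omega'(\xi)=\chi(\xi)\frac{\omega(\xi)}\xi,\qquad\chi(\xi):=\frac12+\frac\xi{\sinh2\xi}.\]
Both factors are positive, even, equal to $1$ at the origin, and strictly decreasing in $|\xi|$. If $\sigma_1=\sigma_2$, then
\begin{equation}\label{eq:quotient}
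\frac{\Phi_3^\sigma}{\xi_3}=\sigma_3\frac{\omega(\xi_3)}{\xi_3}-\sigma_1\int_0^1\omega'(\xi_1+r\xi_3)\,dr.
\end{equation}
This proves the factorization in the mixed case. In the pure case, $\Phi_3^\sigma$ vanishes on the three lines $\xi_j=0$, so $Q^\sigma$ is smooth. It is nonzero off these lines, because $\omega$ is strictly subadditive on $(0,\infty)$. At $(\xi_1,-\xi_1,0)$, we have $|Q^\sigma|=(1-\omega'(\xi_1))/\xi_1^2>0$, with limit $1/2$ at the origin.

In the region of \eqref{eq:Psi}, $\xi_1$ and $\xi_2$ have opposite signs, and $|\xi_1+r\xi_3|\ge\max\{|\xi_3|,\Xi_1/2\}$ for $0\le r\le1$. If $\sigma_1=\sigma_2$, the modulus of \eqref{eq:quotient} is therefore at least $(1-\chi(1/2))\omega(\xi_3)/\xi_3\gtrsim\bra{\xi_3}^{-1/2}$. Its derivatives in $\xi_1$ and $\xi_3$ are $O(\Xi_1^{-1})$ and $O(1)$. If $\sigma_1\ne\sigma_2$, then $|\Phi_3^\sigma|\ge\omega(\Xi_1)\gtrsim\Xi_1^{1/2}$, and the derivatives of $\Phi_3^\sigma$ are $O(\Xi_1^{-1/2})$ and $O(1)$. In both cases \eqref{eq:Psi} follows.
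\end{proof}

By \eqref{eq:system}, the cubic part of $dE/dt$ is
\begin{equation}\label{eq:ME}
M_E[u]:=2\sum_\pm\bra{\p^mu_\pm,\p^m(N_{2,\pm}-b_1\p u_\pm\mp c_1\Lambda u_\pm)}.
\end{equation}
At frequency zero, the multipliers in $b_1+c_1$ reduce to those in $\frac34u_+-\frac54u_-$. The self-interaction of $u_+$ is thus governed, to leading order, by the KdV equation $v_t+\frac16\p^3v+\frac34v\p v=0$. By \cite{MGK,KMGZ}, this equation has a conserved quantity
\[I(v)=\|\p^mv\|_{L^2}^2+J(v),\qquad J=\sum_{d=3}^{m+2}I_d,\]
where $I_d$ is the integral of a differential polynomial of degree $d$ with exactly
\[k_d:=2m+4-2d\]
derivatives in each term. We also write $I_d(\xi)$ for its symmetric symbol, and $J'$ for the $L^2$ gradient of $J$. The conservation of $I$ is equivalent to
\begin{equation}\label{eq:KdV}
-\bra{J'(v),\tfrac16\p^3v+\tfrac34v\p v}=\tfrac32\bra{\p^mv,\p^m(v\p v)}.
\end{equation}
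Since $J$ is translation invariant, we have
\begin{equation}\label{eq:F}
J'(v)\,\p v=\p F(v),\qquad F=\sum_{d=3}^{m+2}F_d,
\end{equation}
where $F_d$ is a differential polynomial of degree $d$ with $k_d$ derivatives.

Set $v_\pm:=Pu_\pm$, and define
\begin{align*}
\cJ&:=\sum_\pm\Big(J(v_\pm)+\frac58\bra{v_\mp,F(v_\pm)}\Big),\\
M_J[u]&:=\sum_\pm\pm\Big(\frac32\bra{\p^mv_\pm,\p^m(v_\pm\p v_\pm)}-\bra{I_3'(v_\pm),(\Lambda-\p-\tfrac16\p^3)v_\pm}\Big).
\end{align*}
We will see that $M_J[u]$ is the main part of $d\cJ/dt$. The multiplier to be divided by the phase is therefore
\[M_3:=M_E+M_J,\qquad\text{and we set}\qquad B_3^\sigma:=\frac{M_3^\sigma}{i\Phi_3^\sigma}.\]
Lemma \ref{lem:symbol} below shows that $B_3^\sigma$ is smooth and grows polynomially. Along the linear flow, the derivative of $B_3[u]$ is $-M_3[u]$. Define the boundary term
\[B:=-\cJ-B_3[u]\]
and the remainder $R_4:=R_E+R_J+R_B$, where
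\begin{equation}\label{eq:R}
R_E:=\frac{dE}{dt}-M_E[u],\qquad R_J:=\frac{d\cJ}{dt}-M_J[u],\qquad R_B:=\frac d{dt}B_3[u]+M_3[u].
\end{equation}
Adding these expressions and integrating in time gives the following identity.

\begin{prop}\label{prop:identity}
As long as Proposition \ref{prop:symmetric} applies,
\[E(t)=E(0)+B(t)-B(0)+\int_0^tR_4(t')\,dt'.\]
\end{prop}

\section{The almost conservation law}\label{sec:est}

In this section we assume in addition that
\begin{equation}\label{eq:assumption}
\|u(t)\|_m\le\ep\le U\delta^2,
\end{equation}
and we allow implicit constants to depend on $U$. Then $E\lesssim\delta^{2m-1}\ep^2$. We call a term \emph{negligible} if it is $O(\delta^{2m}\ep^4)$.

\begin{lem}\label{lem:symbol}
The symbols $B_3^\sigma$ are smooth on $\Gamma_3$. For $i\ne j$, they satisfy
\begin{gather}
|B_3^\sigma|+\min\{|\xi_i|,|\xi_j|\}\,|(\p_{\xi_i}-\p_{\xi_j})B_3^\sigma|\lesssim\Xi_1^{2m}\bra{\Xi_3}^\kappa,\label{eq:B1}\\
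|\Phi_3^\sigma B_3^\sigma|\lesssim\Xi_1^{2m}\Xi_3\bra{\Xi_3}^\kappa.\label{eq:B2}
\end{gather}
\end{lem}

\begin{proof}
For $\ell(\xi)=\xi$ or $\ell=\omega$, the form $2\bra{\p^mv,\p^m(f\ell(D)v)}$ in $(v,v,f)$ has symbol
\[e_\ell(\xi):=\xi_1^{2m}\ell(\xi_2)+\xi_2^{2m}\ell(\xi_1).\]
Since $\ell$ is odd, $e_\ell$ vanishes on all three lines $\xi_j=0$. Its gradient is $O(\Xi_1^{2m})$, so
\begin{equation}\label{eq:e}
|e_\ell|\lesssim\Xi_1^{2m}\Xi_3\lesssim|\xi_1\xi_2\xi_3|\,\Xi_1^{2m-2}.
\end{equation}
Up to permutations, $M_E^\sigma$ is a linear combination of symbols $a(\xi_3)e_\ell(\xi)$ and $\xi_3^{2m}n(\xi_1,\xi_2)$, where $a$ is $K^{-1/2}$ or $S-2$. The symbol $M_J^\sigma$ vanishes for mixed $\sigma$. For pure $\sigma$, it is $\prod_jP(\xi_j)$ times a linear combination of the symmetrization of $e_\xi$ and of
\[I_3(\xi)\sum_{j=1}^3\omega_5(\xi_j),\qquad\text{where}\quad\omega_5(\xi):=\omega(\xi)-\xi+\xi^3/6=O(\xi^5).\]
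Together with Lemma \ref{lem:n}, this shows that $M_3^\sigma$ is smooth and vanishes on the lines $\xi_j=0$. By Lemma \ref{lem:phase}, $B_3^\sigma$ is smooth.

Near the origin, $M_3^\sigma=O(\Xi_1^{2m+1})$. For pure $\sigma$ with sign $\pm$, the leading part of \eqref{eq:ME} is $\mp\frac32\bra{\p^mu_\pm,\p^m(u_\pm\p u_\pm)}$, and it cancels with the first term of $M_J$. Since $a$ is even and $n=O(\Xi_1^3)$, we obtain $M_3^\sigma=O(\Xi_1^{2m+3})$. In both cases, $B_3^\sigma$ vanishes to order $2m$ at the origin. This proves the lemma for $\Xi_1\le1$.

Now let $\Xi_1\ge1$ and, by symmetry, $|\xi_3|=\Xi_3$. In the coordinates $(\xi_1,\xi_3)$, we claim that
\begin{equation}\label{eq:M3}
|\p_{\xi_1}^i\p_{\xi_3}^jM_3^\sigma|\lesssim\bra{\xi_1}^{2m-i}\bra{\xi_3}^\kappa,\qquad i+j\le2.
\end{equation}
If the coefficient $f$ carries the smallest frequency, then $e_\ell=(\xi_1+\xi_3)^{2m}\ell(\xi_1)-\xi_1^{2m}\ell(\xi_1+\xi_3)$ is $\xi_3$ times a symbol of order $2m$. If a factor $v$ carries it, each of the two terms of $e_\ell$ satisfies \eqref{eq:M3}. For the terms containing $n$, we use \eqref{eq:n} if an input has the smallest frequency. If the output has it, we use $\bra{\xi_3}^{2m}\Xi_1^\kappa\lesssim\bra{\xi_3}^{\kappa+2}\Xi_1^{2m-2}$. This proves \eqref{eq:M3}. Since
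\[iB_3^\sigma=\Psi\int_0^1(\p_{\xi_3}M_3^\sigma)(\xi_1,r\xi_3)\,dr,\]
the estimates \eqref{eq:B1} and \eqref{eq:B2} follow from \eqref{eq:Psi} and \eqref{eq:M3}.
\end{proof}

\begin{lem}[Boundary term]\label{lem:boundary}
There is a constant $C_m$, depending only on $m$, such that
\[|B|\le\frac12E+C_m\|Pu\|_{L^2}^{(4m+6)/3}+O(\delta^{2m-1}\ep^3).\]
\end{lem}

\begin{proof}
Integration by parts and the Gagliardo--Nirenberg inequality give
\[|I_d(v)|\lesssim\|\p^mv\|_{L^2}^{\vartheta}\|v\|_{L^2}^{d-\vartheta},\qquad\vartheta=\frac{2m+3-3d/2}m<2.\]
By Young's inequality, $|J(v_+)|+|J(v_-)|$ is bounded by the first two terms in the statement. Lemmas \ref{lem:multi} and \ref{lem:symbol} give $|B_3[u]|\lesssim\delta^{2m-1}\ep^3$. By Lemma \ref{lem:multi} and \eqref{eq:assumption}, we also have $|\bra{v_\mp,F_d(v_\pm)}|\lesssim\delta^{k_d-1}\ep^{d+1}\lesssim\delta^{2m-1}\ep^3$.
\end{proof}

\begin{lem}[Remainder]\label{lem:remainder}
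We have $|R_4|\lesssim\delta^{2m}\ep^4$.
\end{lem}

\begin{proof}
We treat the three terms in \eqref{eq:R} in turn. By \eqref{eq:bounds},
\[\|b_\alpha\|_{m-1}\lesssim\delta\ep,\qquad\|c-1\|_m\lesssim\ep,\qquad\|N\|_m\lesssim\delta\ep^2.\]

\medskip

\emph{Step 1: the term $R_E$.} It is given by \eqref{eq:ME} with $N_3,b_2,c_2$ in place of $N_2,b_1,c_1$. The contribution of $N_3$ is negligible by \eqref{eq:bounds}. By \eqref{eq:e}, the contribution of $f\in\{b_2,c_2\}$ is a trilinear form in $(\p u,\p u,\p f)$ with symbol $O(\Xi_1^{2m-2})$. Lemma \ref{lem:multi} bounds it by $\delta^{2m-3}(\delta\ep)^2\delta\ep^2=\delta^{2m}\ep^4$.

\medskip

\emph{Step 2: the term $R_B$.} It is obtained by replacing one factor $u_{\sigma_j}$ in $B_3[u]$ with
\[N_{\sigma_j}-b\,\p u_{\sigma_j}-\sigma_j(c-1)\Lambda u_{\sigma_j}\]
and summing over $j$. The contribution of $N$ is negligible by \eqref{eq:B1} and Lemma \ref{lem:multi}. Let $\xi_4$ be the frequency of the coefficient $b$ or $c-1$, and let $\ell_j(\xi)=\xi$ or $\ell_j=\sigma_j\omega$, respectively. Let $\xi^{(j)}\in\Gamma_3$ be obtained from $(\xi_1,\xi_2,\xi_3)$ by adding $\xi_4$ to the $j$th entry, and put $\beta_j:=B_3^\sigma(\xi^{(j)})$. Up to a constant, the resulting symbol on $\Gamma_4$ is
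\begin{equation}\label{eq:mu}
\mu=\sum_{j=1}^3\ell_j(\xi_j)\beta_j=\beta_1\sum_{j=1}^3\ell_j(\xi_j)+\sum_{j=2}^3\ell_j(\xi_j)(\beta_j-\beta_1).
\end{equation}
With $\Theta:=\Xi_1^{2m}\bra{\Xi_3}^\kappa$, computed on $\Gamma_4$, we claim that
\begin{equation}\label{eq:muclaim}
|\mu|\lesssim\Xi_3\Theta\quad\text{for }c-1,\qquad\qquad|\mu|\lesssim\min\{\Xi_3,|\xi_4|\}\Theta\quad\text{for }b.
\end{equation}

We may assume that $|\xi_1|\ge|\xi_2|\ge|\xi_3|$. Each triple $\xi^{(j)}$ has an entry of size $O(\Xi_3)$, so $|\beta_j|\lesssim\Theta$. For $j=2,3$,
\[|\xi_j||\beta_j-\beta_1|\lesssim\min\{|\xi_j|,|\xi_4|\}\Theta\le\min\{\Xi_3,|\xi_4|\}\Theta.\]
This is immediate if $|\xi_j|\le2|\xi_4|$. Otherwise it follows from \eqref{eq:B1} on the segment from $\xi^{(1)}$ to $\xi^{(j)}$.

Consider the first term on the right of \eqref{eq:mu}. If $|\xi_4|>4|\xi_2|$, then $\Xi_3=|\xi_2|$ and all entries of $\xi^{(1)}$ are $O(\Xi_3)$. The term is then $O(\Xi_1\Xi_3^{2m}\bra{\Xi_3}^\kappa)=O(\Xi_3\Theta)$. If $|\xi_4|\le4|\xi_2|$, then $|\xi_4|\lesssim\Xi_3$. The sum $\sum_j\ell_j(\xi_j)$ equals $-\xi_4$ for $b$, and $\Phi_3^\sigma(\xi^{(1)})+O(|\xi_4|)$ for $c-1$. In the latter case we use \eqref{eq:B2}. This proves \eqref{eq:muclaim}.

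Lemma \ref{lem:multi} now shows that the contribution of $c-1$ is negligible. For $b$, we let $\mu/\xi_4$ act on $b_\alpha$. We apply Lemma \ref{lem:multi} with $(k,l)=(2m-1,1)$ where $\xi_4$ is one of the two largest frequencies, and with $(k,l)=(2m,0)$ elsewhere. The result is $O(\delta^{2m-1}\ep^3\|b_\alpha\|_{m-1})$, which is negligible.

\medskip

\emph{Step 3: the derivative of $J(v_+)$.} We will use the following observation. Suppose that a symbol on $\Gamma_4$ has gradient $O(\Xi_1^{2m})$ and vanishes whenever two frequencies vanish. Then it is $O(\Xi_1^{2m}\Xi_3)$. By Lemma \ref{lem:multi}, it gives a negligible term when all four factors satisfy $\|\cdot\|_m\lesssim\ep$. We call such a symbol \emph{null}.

Write $v=v_+$. Then
\begin{equation}\label{eq:v}
\p_tv+b\,\p v+c\Lambda v=r:=PN_++[b,P]\p u_++[c,P]\Lambda u_+,\qquad\|r\|_{m-2}\lesssim\delta^3\ep^2.
\end{equation}
For $N_2$, this bound follows from the second estimate in \eqref{eq:n}. For $N_3$, it follows from \eqref{eq:bounds} and $\ep\lesssim\delta^2$. The commutators act on $(b_\alpha,\p u_+)$ and $(c_\alpha,\Lambda u_+)$, with bounded symbols that vanish when both frequencies lie in $[-1/2,1/2]$. Their $\|\cdot\|_{m-2}$ norms are therefore bounded by $\delta$ times the product of the $\|\cdot\|_{m-1}$ norms of the inputs.

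Since $k_d\le2m-2$ and $\ep\lesssim\delta^2$, Lemma \ref{lem:multi} gives
\begin{equation}\label{eq:dual}
|\bra{J'(v),f}|\lesssim\delta^{2m-3}\ep^2\|f\|_{m-2},\qquad|\bra{F(v),f}|\lesssim\delta^{2m-3}\ep^3\|f\|_{m-2}.
\end{equation}
Decompose
\[b+c-1=\tfrac34v-\tfrac54v_-+f_0+b_2.\]
Here $f_0-c_2$ is obtained from $u$ by multipliers that are $O(\xi^2)$, so $\|f_0\|_{m-2}\lesssim\delta^2\ep$. By \eqref{eq:dual}, the terms $\bra{J',r}$, $\bra{J',f_0\p v}$, and $\bra{J',b_2\p v}=-\bra{F,\p b_2}$ are negligible. Using \eqref{eq:KdV} and \eqref{eq:F}, we obtain, up to negligible terms,
\begin{equation}\label{eq:dJ}
\begin{aligned}
\frac d{dt}J(v)={}&\tfrac32\bra{\p^mv,\p^m(v\p v)}-\bra{J'(v),(\Lambda-\p-\tfrac16\p^3)v}\\
&-\tfrac54\bra{\p v_-,F(v)}-\bra{J'(v),(c-1)(\Lambda-\p)v}.
\end{aligned}
\end{equation}

In the second term, the contribution of $I_4$ has symbol proportional to $I_4(\xi)\sum_j\omega_5(\xi_j)$. This is null, since $\omega_5$ is odd. For $d\ge5$, we have $k_d+5<2m$, and the contribution of $I_d$ is $O(\delta^{k_d+4}\ep^d)$, which is negligible.

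For the last term, put $\omega_3(\xi):=\omega(\xi)-\xi=O(\xi^3)$. The contribution of $I_3$ has symbol proportional to $\sum_{j\le3}\omega_3(\xi_j)I_3(\xi^{(j)})$. This is null, since $\omega_3$ is odd and $I_3(0)=0$. For $d\ge4$, we have $k_d+3<2m$, and the contribution of $I_d$ is $O(\delta^{k_d+2}\ep^{d+1})$, which is negligible.

Thus, up to negligible terms, $dJ(v)/dt$ is the sum of the $+$ part of $M_J[u]$ and $-\frac54\bra{\p v_-,F(v)}$.

\medskip

\emph{Step 4: the interaction of the two waves.} We claim that
\begin{equation}\label{eq:dC}
\frac d{dt}\bra{v_-,F(v)}=2\bra{\p v_-,F(v)}+O(\delta^{2m}\ep^4).
\end{equation}
The function $v_-$ satisfies the analogue of \eqref{eq:v} with $-c\Lambda$ in place of $c\Lambda$. By \eqref{eq:F}, the form $\bra{v_-,F_d(v)}$ has a homogeneous polynomial symbol of degree $k_d$.

The terms $r$ and $(c-1)\Lambda v_\pm$ are $O(\delta\ep^2)$ in $\|\cdot\|_{m-2}$, so they contribute $O(\delta^{k_d}\ep^{d+2})$. This is negligible. The sum of the terms containing $b$ vanishes for constant $b$, so its symbol is divisible by the frequency of $b$. It is therefore a form in $(b_\alpha,v_-,v,\dots,v)$ with a symbol of degree $k_d$, and it obeys the same bound.

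In the linear terms, replacing $\Lambda$ by $\p$ gives $2\bra{\p v_-,F(v)}$. For $d\ge4$, the error in doing so is $O(\delta^{k_d+2}\ep^{d+1})$, as before. For $d=3$, its symbol is proportional to
\[F_3(\xi_1,\xi_2,\xi_3)\big(\omega_3(\xi_1)+\omega_3(\xi_2)+\omega_3(\xi_3)-\omega_3(\xi_4)\big).\]
This is null, because $\omega_3$ is odd and \eqref{eq:F} implies $F_3(\xi_1,0,0)=0$. Hence \eqref{eq:dC} holds.

Multiplied by $5/8$, the main term of \eqref{eq:dC} cancels the term left over in Step 3. The equation for $v_-$ has the same form as that for $v_+$ after changing the signs of $t$ and $b$, because $-b_1+c_1$ reduces to $\frac34u_--\frac54u_+$ at frequency zero. Steps 3 and 4 therefore apply to the $-$ part of $\cJ$ with the opposite sign. Thus $R_J$ is negligible.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

By the symmetry $(t,\psi)\mapsto(-t,-\psi)$, we only consider $t\ge0$. Note that $\ep\delta^{-1/2}\le U^{1/4}\ep^{3/4}$. A function that is $O(\ep)$ in $\|\cdot\|_m$ is therefore small in $H^m$ when $\ep_0$ is small.

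\subsection{Passing between the two sets of variables}
We use the standard composition estimate, which is invariant under the scaling in our norms: if $j\ge3$ and $\|x_\alpha-1\|_{L^\infty}\le1/2$, then
\begin{equation}\label{eq:moser}
\|h\circ x\|_j\lesssim\|h\|_j\big(1+\|x_\alpha-1\|_{j-1}\big).
\end{equation}
At $t=0$, we have $\|\eta\|_{m+2}+\|\psi_x\|_{m+2}\le\ep$. Since $y=\eta\circ x$ and $x_\alpha-1=Ky$, it follows that
\[\|y\|_{m+2}\lesssim\ep(1+\|y\|_{m+2}),\]
and hence $\|y\|_{m+2}\lesssim\ep$. By \eqref{eq:dictionary}, the functions $z_\alpha-1$, $\varphi_\alpha=x_\alpha\,(\psi_x\circ x)$, and $w$ are $O(\ep)$ in $\|\cdot\|_{m+1}$. Setting
\[\mathcal N(t):=\|\tau(t)\|_m+\|V(t)\|_{m,1/2},\]
we conclude that
\begin{equation}\label{eq:initial}
\mathcal N(0)\lesssim\ep,\qquad E(0)\lesssim\delta^{2m-1}\ep^2,\qquad\mathcal H\lesssim\ep^2/\delta.
\end{equation}

Conversely, suppose that $\mathcal N(t)$ is small. We have $\eta\circ x=K^{-1}(x_\alpha-1)$ and $\psi_x\circ x=\Re(wz_\alpha)/x_\alpha$. Applying \eqref{eq:moser} to the inverse map $x^{-1}$, first with $h=1/x_\alpha-1$ and then with these two functions, we obtain
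\begin{equation}\label{eq:back}
\|\eta(t)\|_m+\|\psi_x(t)\|_m\lesssim\mathcal N(t).
\end{equation}

\subsection{The continuity argument}
Let $L\ge1$ be a constant to be chosen. Suppose that the solution exists on $[0,t]$, where $t\le T/(\ep^2\delta)$, and that $\mathcal N\le L\ep$ there. If $\ep_0$ is small in terms of $L$, Proposition \ref{prop:symmetric} applies. The results of Section \ref{sec:est} then hold with $\ep$ and $U$ multiplied by a constant depending on $L$.

The low frequencies are controlled by the Hamiltonian. The differences $s-Ky$ and $\nu-K^{1/2}V$, as well as $V-\varphi_\alpha$, are at least quadratic in $(\tau,V)$. They are thus $O(L^2\ep^2)$ in $\|\cdot\|_m$. If $L^2\ep_0\le1$, then \eqref{eq:dictionary} and \eqref{eq:initial} give
\[\|Pu(t)\|_{L^2}^2\lesssim\mathcal H+L^4\ep^4/\delta\lesssim\ep^2/\delta,\]
with constants independent of $L$. Since $\ep^2/\delta\le U^2\delta^3$, it follows that
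\[\|Pu(t)\|_{L^2}^{(4m+6)/3}\lesssim U^{4m/3}\delta^{2m-1}\ep^2.\]
Proposition \ref{prop:identity} and Lemmas \ref{lem:boundary} and \ref{lem:remainder} now yield
\[\frac12E(t)\le\frac32E(0)+C(m,U)\delta^{2m-1}\ep^2+C(m,U,L)\delta^{2m-1}\ep^2(\ep+\ep^2\delta t).\]
Since $\mathcal N^2\sim\|u\|_m^2\lesssim\delta\|Pu\|_{L^2}^2+\delta^{1-2m}E$, we arrive at
\[\mathcal N(t)^2\le\big(C_1+C_2(\ep_0+T)\big)\ep^2.\]
Here $C_1$ depends only on $m$ and $U$, while $C_2$ may also depend on $L$.

Choose $L$ so that $L^2\ge8C_1$ and $\mathcal N(0)\le L\ep/2$. Then choose $\ep_0$ and $T$ so that $C_2(\ep_0+T)\le C_1$. The bound $\mathcal N\le L\ep$ then improves to $\mathcal N\le L\ep/2$. By continuity, the latter holds for all $t\le T/(\ep^2\delta)$ in the interval of existence. By \eqref{eq:back}, the solution satisfies \eqref{eq:mainbound} and stays small in $H^{s_0}$. Theorem \ref{thm:lwp} therefore continues it up to time $T/(\ep^2\delta)$. This proves Theorem \ref{thm:main}. \qed

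\subsection{Proof of Corollary \ref{cor:ursell}}
Set $\delta_*:=(\ep^2/\delta)^{1/3}$, so that $\delta\le\delta_*\le\ep_1^{1/3}$. Replacing $\delta$ by $\delta_*$ in the definition of $\|\cdot\|_{m+2}$ increases this norm by a factor of at most $(\delta_*/\delta)^{1/2}$. Since
\[\ep(\delta_*/\delta)^{1/2}=\delta_*^2,\]
the data satisfy the hypotheses of Theorem \ref{thm:main} with $U=1$ and with $(\delta_*^2,\delta_*)$ in place of $(\ep,\delta)$, provided that $\ep_1$ is small. The solution therefore exists for $|t|\le T\delta_*^{-5}=T(\delta/\ep^2)^{5/3}$. On this interval, \eqref{eq:mainbound} gives $\|\eta_x\|_{L^\infty}\lesssim\delta_*^3=\ep^2/\delta$. \qed

\end{document}
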